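# Linear-Time Flow-Augmentation with Applications to Boolean MinCSP and Weighted Cut Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a *linear-time* algorithm for directed flow-augmentation. Given a digraph with $n$ vertices and $m$ arcs, terminals $s,t$ and a parameter $k$, it adds random undeletable arcs in time $O(k^2(n+m))$. Each minimal $s$-$t$ cut of size at most $k$ becomes a minimum cut with probability $2^{-O(k\log k)}$. The algorithm of Kim, Kratsch, Pilipczuk and Wahlström (STOC 2022) takes polynomial time and succeeds with probability $2^{-O(k^4\log k)}$.

We derive two consequences for inputs of size $N$ with weights below $W$.

1. For every finite Boolean constraint language, MinCSP is either W[1]-hard or solvable in time $2^{O(k^2\log k)}N$. The weighted problem is either W[1]-hard or solvable in time $2^{O(k^2\log k)}N\log W$.
2. Weighted $st$-Cut, Weighted Chain SAT and Weighted Directed Feedback Vertex Set are solvable in time $f(k)N\log W$. Weighted Edge Multicut is solvable in almost-linear FPT time.

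## 1 Introduction.

Once a problem is known to be fixed-parameter tractable, one can ask whether its dependence on the input size can be made linear. For unweighted cut problems the answer is often yes. Linear-time FPT algorithms exist for Almost 2-SAT [IOY14, RS14] and Directed Feedback Vertex Set [LRS18]. An almost-linear algorithm for Edge Multicut was found recently [ALLS26].

These algorithms move a cut to an extreme position without increasing its size. This step fails when arcs have weights, because the new cut may be heavier. It also fails when arcs are deleted in groups. Such problems were shown to be tractable through *flow-augmentation*, introduced by Kim, Kratsch, Pilipczuk and Wahlström [KKPW-I, KKPW-II, KKPW-III]. This technique changes the graph until the unknown solution is a minimum cut.

Undirected flow-augmentation takes linear time for fixed $k$ [KKPW-II]. The main applications need the directed version. To our knowledge, no near-linear bound was known for that version or for the problems below. We give such bounds.

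**Flow-Augmentation.** Our first result is the following. Section 4 proves a stronger form, which also covers cuts that are not minimal.

**Theorem 1.1.** *Given a digraph $G$, vertices $s,t$ and an integer $k$, one can compute in time $O(k^2(n+m))$ a random set $A$ of infinite-capacity arcs with the following property. Each inclusion-wise minimal $s$-$t$ cut of $G$ with at most $k$ arcs is a minimum $s$-$t$ cut of $G+A$ with probability $2^{-O(k\log k)}$.*

The closest earlier result is that of [KKPW-I], quoted in the abstract. A rooted variant has recently been applied to connectivity oracles [ASW26]. Our proof relies on neither theorem.

**Boolean MinCSP.** Fix a finite set $\Gamma$ of Boolean relations. An instance of $\mathrm{MinCSP}(\Gamma)$ is a list of constraints over $\Gamma$ and an integer $k$. The task is to find an assignment that violates at most $k$ constraints. The weighted version asks for such an assignment that minimizes the total weight of the violated constraints.

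The complexity of these problems depends on the following notions.

- A relation is *bijunctive* if it is defined by a 2-CNF formula.
- It is *IHS-B$^-$* if it is defined by positive unit clauses, implications $x\to y$, and clauses whose literals are all negative.
- Its *Gaifman graph* joins coordinates $i,j$ if the projection to $(i,j)$ is not $\{0,1\}^2$.
- Its *arrow graph* joins $i,j$ if, in one of the two orders, this projection contains $(0,0)$ and $(1,1)$ but not $(1,0)$.
- A graph is *$2K_2$-free* if any two disjoint edges are joined by a third edge.

**Theorem 1.2.** *Let $\Gamma$ be a finite Boolean language.*

1. *Suppose all relations are bijunctive and have $2K_2$-free Gaifman graphs. Then $\mathrm{MinCSP}(\Gamma)$ is solvable in time $2^{O(k\log k)}N$, and its weighted version in time $2^{O(k^2\log k)}N\log W$.*
2. *Suppose all relations are IHS-B$^-$ and have $2K_2$-free arrow graphs. Then $\mathrm{MinCSP}(\Gamma)$ is solvable in time $2^{O(k^2\log k)}N$. If the arrow graphs have no edges, the weighted version is solvable in time $2^{O(k)}N$.*

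The problem is trivial if some constant assignment satisfies every relation of $\Gamma$. By the dichotomy of [KKPW-III], every other case not covered by Theorem 1.2 is W[1]-hard, up to exchanging $0$ and $1$. Thus their whole tractable side admits linear FPT time, with an extra factor $\log W$ for weights. The algorithms in [KKPW-III] take time $2^{k^{O(1)}}N^{O(1)}$.

**Weighted Cut Problems.** Each of the following problems asks for a minimum-weight solution among those with at most $k$ elements.

- *Weighted $st$-Cut:* delete arcs of a digraph to destroy all $s$-$t$ paths.
- *Weighted $\ell$-Chain SAT:* the arcs are partitioned into paths of length at most $\ell$, and we delete whole paths to destroy all $s$-$t$ paths.
- *Weighted Directed Feedback Vertex Set:* delete vertices to destroy all directed cycles.
- *Weighted Edge Multicut:* delete edges of an undirected graph to separate all given terminal pairs.

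The first three were shown to be FPT in [KKPW-I], and the last in [KMPSW24].

**Theorem 1.3.** *The following running times are achievable.*

1. *$2^{O(k\log k)}N\log W$ for Weighted $st$-Cut, and for Weighted $\ell$-Chain SAT with $\ell$ fixed.*
2. *$2^{O(k^2\log k)}N\log W$ for Weighted Directed Feedback Vertex Set.*
3. *$f(k)N^{1+o(1)}\log W$ for Weighted Edge Multicut, for some function $f$.*

The algorithms in Theorems 1.2 and 1.3 are randomized. They never return an infeasible solution. If a solution exists, they return one with probability at least $1/2$, and in the weighted case an optimal one.

## 2 Technical Overview.

**Flow-Augmentation.** Let $S$ be the source side of the unknown cut, and let $T$ be the set of vertices that reach $t$ without using the cut. We may add any arc that does not leave $S$.

We cannot guess individual vertices of $S$ or $T$. Instead we maintain vertex sequences, called *guides*, of which an unknown prefix lies in $S$ or in $T$. Suppose a residual path leads from such a prefix in $S$ to such a prefix in $T$. Then we can connect all Pareto-minimal residual connections between the two guides into one augmenting path. The added arcs are safe wherever the prefixes end.

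Otherwise we push the minimum cut determined by the prefixes further. We divide a flow path into blocks, according to the first guide vertex that reaches them. Only $2k$ blocks before the relevant position meet the complement of $S$. A random selection of blocks therefore gives a new guide that reaches a new endpoint of the cut. There are $O(k)$ endpoints and at most $k$ augmentations. So $O(k)$ graph searches suffice, and there is no recursion.

**From Cuts to Constraints.** After augmentation, a solution chooses one arc on each flow path. As in [KKPW-I], we discard groups of arcs until the remaining ones occur in a consistent order along the paths. We apply this to the implication graph of a 2-CNF formula, where an order may also be reversed. The result is a system of at most $k$ ordered variables with linear total size.

To minimize weight, we remove the reversals by branching along cycles of constraints. A similar idea is used in [KKPW-III]. What remains is a minimum cut problem in which every finite cut has at most $k$ arcs. Capacity scaling solves it with $O(k\log W)$ augmentations.

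**Organization.** Section 4 proves Theorem 1.1. Sections 5 and 6 develop the ordered systems, and Section 7 applies them to 2-CNF formulas. Sections 8 and 9 prove Theorems 1.2 and 1.3.

## 3 Preliminaries.

We assume $k\ge2$. Weights are positive integers below $W$, and arithmetic on them takes constant time. To *guess* an object is to choose it uniformly at random.

**Networks and Star Cuts.** A *network* is a digraph with distinct terminals $s,t$, where parallel arcs are allowed. Each arc is either a *unit* arc or a *crisp* arc of infinite capacity. Cuts consist of unit arcs. We write $\delta(S)$ for the set of arcs leaving $S$.

**Definition 3.1** ([KKPW-I])**.** A set $Z=\delta(S)$ of unit arcs is a *star cut* with *source side* $S$ if $s\in S$, $t\notin S$, and $s$ reaches every vertex of $S$ within $G[S]$. Let $T$ be the set of vertices that reach $t$ in $G-Z$. Then $\mathrm{core}_G(Z)$ is the set of arcs of $Z$ with head in $T$.

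The sets $S$ and $T$ are disjoint. The core is exactly the set of arcs entering $T$, so it is an $s$-$t$ cut. A minimal $s$-$t$ cut is a star cut equal to its own core. If we add crisp arcs that do not leave $S$, then $Z$ remains a star cut, and $T$ and the core can only grow.

**Flows.** A *flow* $\mathcal P$ is a collection of simple $s$-$t$ paths that share no unit arc. Its *residual graph* $D$ contains all crisp arcs, all unused unit arcs, and the reverse of every used arc. We write $u\leadsto v$ if $u$ reaches $v$ in $D$. On a path of $\mathcal P$, every vertex reaches all earlier vertices in $D$.

**Observation 3.2.** *If $|Z|\le k$, then at most $k$ arcs of $D$ leave $S$, and at most $k$ enter $T$.*

*Proof.* An arc of $D$ leaving $S$ is an unused arc of $Z$ or the reverse of a used arc entering $S$. Every flow path leaves $S$ more often than it enters. So there are at most as many arcs of the second kind as there are used arcs of $Z$. The argument for $T$ is symmetric. ∎

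## 4 Flow-Augmentation: Proof of Theorem 1.1.

Theorem 1.1 is the special case of the next theorem in which $Z$ is a minimal cut.

**Theorem 4.1.** *Given a network $G$ and an integer $k$, one can compute in time $O(k^2(n+m))$ a random set $A$ of $O(kn)$ crisp arcs and a flow $\mathcal P$ in $G+A$. For every star cut $Z=\delta(S)$ with $|Z|\le k$, the following hold together with probability $k^{-O(k)}$.*

1. *No arc of $A$ leaves $S$.*
2. *Every path of $\mathcal P$ contains exactly one arc of $Z$, and these arcs form $\mathrm{core}_{G+A}(Z)$.*

Fix $Z$ and $S$. We maintain $A$ and $\mathcal P$, both initially empty. The graph $D$ and the set $T$ always refer to the current network $G+A$. We analyze executions in which no added arc leaves $S$.

A *guide* is a sequence of distinct vertices, declared to be *left* or *right*. The *good part* of a left guide is its longest prefix contained in $S$. The good part of a right guide is its longest prefix contained in $T$. The algorithm does not know the good parts.

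For a left guide $g=(g_1,g_2,\dots)$, let
$$\tau_g(v)=\min\{a: g_a\leadsto v\},$$
with $\min\emptyset=\infty$. To compute $\tau_g$ in linear time, search from $g_1,g_2,\dots$ in turn without revisiting vertices. The function $\tau_g$ is non-decreasing along every flow path.

### 4.1 Joining Two Guides.

The operation $\mathrm{Join}(g,h)$ takes a left guide $g$ and a right guide $h$. Consider the pairs $(a,c)$ with $g_a\leadsto h_c$. If there are none, it does nothing. Otherwise let $(a_1,c_1),\dots,(a_q,c_q)$ be the coordinate-wise minimal pairs, ordered so that
$$a_1<\dots<a_q,\qquad c_1>\dots>c_q .$$
They are found by scanning the values $\tau_g(h_c)$. The operation adds the crisp arcs
$$s\to g_{a_1},\qquad h_{c_r}\to g_{a_{r+1}}\ \ (1\le r<q),\qquad h_{c_q}\to t .$$
Now $s\leadsto t$. It augments the flow by one unit and decomposes the result into simple paths, discarding cycles.

**Lemma 4.2.** *If the good part of $g$ reaches the good part of $h$ in $D$, then no arc added by $\mathrm{Join}(g,h)$ leaves $S$.*

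*Proof.* Good parts are prefixes, so some minimal pair $(a_p,c_p)$ has both vertices in the good parts. Then $g_{a_r}\in S$ for $r\le p$, and $h_{c_r}\in T$ for $r\ge p$. Every new arc therefore has its head in $S$ or its tail in $T$. ∎

### 4.2 Extending a Guide.

The operation $\mathrm{Extend}(g,P)$ takes a left guide $g$ and a path $P\in\mathcal P$. Call $v\ne t$ a *breakpoint* of $P$ if its successor on $P$ has a larger value of $\tau_g$. A *block* is the subpath from a breakpoint to the next one, or from the last breakpoint to $t$.

The operation keeps each block independently with probability $1/(2k)$. The vertices of the kept blocks, in their order on $P$, form a new left guide. For a right guide, the operation is defined in the reversed network with $s$ and $t$ exchanged.

**Lemma 4.3.** *Let $u$ be the last vertex of $P$ that is reachable in $D$ from the good part of $g$. Suppose that $u$ exists and lies in $S$. Let $z$ be the first arc of $Z$ on the subpath of $P$ starting at $u$. With probability at least $1/(8k)$, the block containing $z$ is kept and all earlier kept blocks lie in $S$. In this event, the tail of $z$ is in the good part of the new guide.*

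*Proof.* By its choice, $u$ is a breakpoint. The subpath from $u$ to the tail of $z$ lies in $S$. Call a block before $u$ *bad* if it is not contained in $S$. A bad block contains an arc of $Z$ or starts outside $S$. At most $k$ blocks contain an arc of $Z$.

Consider a breakpoint $v\notin S$ before $u$, and let $a=\tau_g(v)$. Since $a<\tau_g(u)$, the vertex $g_a$ is in the good part, and hence in $S$. Take a path from $g_a$ to $v$ in $D$. It contains an arc leaving $S$.

Every vertex $w$ of this path has $\tau_g(w)=a$. Indeed, $g_a\leadsto w$ gives $\tau_g(w)\le a$, and $w\leadsto v$ gives $a\le\tau_g(w)$. Different breakpoints have different values of $\tau_g$, so their paths are vertex-disjoint. By Observation 3.2, there are at most $k$ such breakpoints.

Thus at most $2k$ blocks are bad. We drop all of them and keep the block of $z$ with probability at least
$$\frac1{2k}\Bigl(1-\frac1{2k}\Bigr)^{2k}\ge\frac1{8k}.\qquad\blacksquare$$

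The symmetric statement holds for right guides, with $T$ in place of $S$ and the core in place of $Z$.

### 4.3 Proof of Theorem 4.1.

**The Algorithm.**

1. Start with the left guide $(s)$ and the right guide $(t)$.
2. Guess a number of rounds between $0$ and $3k$. In each round, guess an operation Join or Extend with its arguments, and perform it. All guides are retained.
3. Fix the current residual graph. For every $P\in\mathcal P$, guess a left guide $g$ and sample blocks as in $\mathrm{Extend}(g,P)$. Replace each maximal subpath of $P$ whose arcs lie outside the kept blocks by one new crisp arc with the same ends. Return $A$ and the new paths.

**Correctness.** We describe a successful sequence of choices. Let $C$ be the set reachable in $D$ from the good parts of all left guides. Let $C'$ be the set that reaches, in $D$, the good part of some right guide. Then $s\in C$ and $t\in C'$. In each round, use the first case that applies.

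*Case 1: $C\cap C'\ne\emptyset$.* Two guides satisfy the hypothesis of Lemma 4.2, and we join them. The flow grows by one. Since $Z$ remains a cut, this case occurs at most $k$ times.

*Case 2: $S\not\subseteq C$.* All of $S$ is reachable from $s$ within $G[S]$. So $G[S]$ has an arc $uv$ with $u\in C$ and $v\notin C$. This arc is not in $D$, so it lies on a flow path $P$. The set $C$ meets $P$ in a prefix, which ends at $u$.

Choose a left guide $g$ whose good part reaches $u$, and perform $\mathrm{Extend}(g,P)$. In the event of Lemma 4.3, the tail of some $z\in Z$ enters a good part. Since $uv\notin Z$, this tail lies at or after $v$. It was therefore outside $C$, and in no good part of a left guide. The arcs of $Z$ have at most $k$ tails, so this case occurs at most $k$ times.

*Case 3: $T\not\subseteq C'$.* Every vertex of $T$ reaches $t$ within $(G+A)[T]$. By the symmetric argument, extending a right guide puts a new head of an arc of $Z$ into a good part. Good parts never shrink, because $T$ only grows. So this case also occurs at most $k$ times.

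After at most $3k$ rounds, we have
$$S\subseteq C,\qquad T\subseteq C',\qquad C\cap C'=\emptyset .$$
No arc of $D$ leaves $C$. Every core arc goes from $S$ to $T$, so it leaves $C$ and is used by the flow. Each flow path enters $T$, and it leaves $C$ exactly once. Hence each path contains exactly one core arc. After that arc the path avoids $S$, so it stays in $T$.

Before its core arc, a path $P$ may still leave and re-enter $S$. Step 3 removes these excursions. The tail $u\in S$ of the core arc is the last vertex of $P$ in $C$. Choose a guide whose good part reaches $u$. In the event of Lemma 4.3, the new path stays in $S$, uses the same core arc, and then stays in $T$. Each new arc has both ends in $S$ or both in $T$. Thus $T$ and the core do not change, and both conclusions hold.

There are at most $4k$ operations, each chosen from $O(k^2)$ possibilities. Each sampling step succeeds with probability at least $1/(8k)$. The total success probability is $k^{-O(k)}$.

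**The Running Time.** There are $O(k)$ operations and $O(k)$ flow paths. Each operation adds $O(n)$ arcs. It takes time $O(m+kn)$, including the decomposition of the flow. ∎

## 5 Staircase Systems.

A *staircase system* has variables $y_1,\dots,y_\kappa$, where $y_a$ ranges over $\{1,\dots,n_a\}$. Each value of each variable has a weight. A *constraint* concerns two distinct variables $y_a,y_{a'}$ and has signs $\sigma,\sigma'\in\{+1,-1\}$. It is a relation that remains true when $\sigma y_a$ or $\sigma' y_{a'}$ decreases. We store it as a table that gives the extreme allowed value of one variable for each value of the other.

Constraints with the same variables and signs can be intersected, so we assume that there are at most $2\kappa^2$ constraints. The system is *monotone* if $\sigma\ne\sigma'$ in every constraint. Deleting values from a domain preserves these properties.

**Lemma 5.1.** *Consider a staircase system with $\kappa\le k$, and let $M=\sum_a n_a$.*

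1. *One can find a solution, or report that none exists, in time $k^{O(1)}M$. For a satisfiable monotone system, the coordinate-wise least solution can be found in this time.*
2. *For a monotone system, a minimum-weight solution can be found in time $k^{O(1)}M\log W$.*
3. *For any system, a minimum-weight solution can be found in time $2^{O(k^2\log k)}M\log W$.*

*Proof.* (1) Introduce Boolean variables $[y_a\ge p]$ for $1\le p\le n_a+1$. The first is true, the last is false, and each implies its predecessor. Every table entry becomes a 2-clause, so we obtain a 2-SAT instance of size $k^{O(1)}M$. In a monotone system, all these clauses are implications between the Boolean variables. Propagating the true ones gives the least solution.

(2) First check satisfiability. Build a network on the Boolean variables. Identify all $[y_a\ge1]$ with the source and all $[y_a\ge n_a+1]$ with the sink. Every implication is an infinite arc. Add an arc from $[y_a\ge p]$ to $[y_a\ge p+1]$ whose capacity is the weight of $y_a=p$. Finite cuts correspond to solutions of the same weight, and each has exactly $\kappa$ arcs.

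Use capacity scaling [Gab85], revealing the bits of the capacities from the most significant one. When a bit is revealed, twice the previous maximum flow is feasible. The previous minimum cut shows that this flow is within $\kappa$ of the new maximum. So each bit needs at most $\kappa$ augmentations.

(3) Form a multigraph on the variables with one edge per constraint, labelled $-\sigma\sigma'$. Reversing the domain of a variable negates the labels of its edges. If the labels on every cycle have product $+1$, suitable reversals make the system monotone, and we apply (2).

Otherwise take a cycle whose labels have product $-1$. Rename its variables $y_1,\dots,y_r$, and put $y_{r+1}=y_1$. Let $R_i$ be its constraint between $y_i$ and $y_{i+1}$. We branch so that each branch loses a constraint.

A *threshold* $\theta\in\{0,\dots,n_i\}$ divides the domain of $y_i$ into a low side $y_i\le\theta$ and a high side $y_i>\theta$. For a constraint containing $y_i$, the *safe* side is the low side if the sign of $y_i$ is $+1$, and the high side otherwise.

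Given a threshold for $y_i$, consider the values of $y_{i+1}$ that satisfy $R_i$ together with every safe value of $y_i$. They form the safe side of a threshold for $y_{i+1}$. These two thresholds have the following properties.

- If both variables are safe, then $R_i$ holds.
- If $R_i$ holds, then at least one variable is safe. Indeed, moving an unsafe value of $y_i$ to any safe value preserves $R_i$.

Start with a threshold $\theta$ for $y_1$ and propagate it around the cycle. This gives a second threshold $F(\theta)$ for $y_1$. Composing the tables gives $F$ for all $\theta$ in time $k^{O(1)}M$.

Suppose that a solution has exactly one safe variable in each $R_i$. Then consecutive variables are on the same side when the label is $+1$, and on opposite sides when it is $-1$. The labels have product $-1$. Hence $y_1$ is low for one of $\theta,F(\theta)$ and high for the other.

Take the least $\theta\ge0$ with $F(\theta+1)\le\theta+1$. It exists because $F(n_1)\le n_1$, and it satisfies $F(\theta)\ge\theta$. Propagate both $\theta$ and $\theta+1$. Suppose a solution has no $R_i$ with two safe variables in either propagation. The first propagation gives $y_1>\theta$, and the second gives $y_1\le\theta+1$.

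The following $2r+1$ branches therefore cover all solutions.

- Choose one propagation and one $R_i$. Restrict both variables to their safe sides, and delete $R_i$.
- Fix $y_1=\theta+1$, and replace its constraints by domain restrictions.

The search tree has degree at most $2k+1$ and depth at most $2k^2$. ∎

## 6 From Bundled Cuts to Staircase Systems.

Suppose the unit arcs of a network $G$ are partitioned into *bundles* of size at most $b$. The network may also have a *negation*, which is an involution $v\mapsto\neg v$ on its vertices.

Let $e,e'$ be arcs of a bundle $B$. There is a *positive link* from $e$ to $e'$ if there are endpoints $v$ of $e$ and $v'$ of $e'$ such that $v=v'$ or $B$ contains an arc $v\to v'$. A *negative link* is defined in the same way with $\neg v'$ in place of $v'$.

**Definition 6.1.** A star cut $Z=\delta(S)$ is *linked* if the following hold.

1. $S$ contains no pair $v,\neg v$.
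2. Let $\mathrm{core}_G(Z)\subseteq Z^*\subseteq Z$, and let $B$ be a bundle meeting $Z^*$. Then $Z^*\cap B$ contains an arc incident with $s$ or $t$, or it is connected by links when their directions are ignored.

**Lemma 6.2.** *Given $G$ and integers $k\le K$, one can compute in time $(bK)^{O(1)}(n+m)$ a random set $A$ of crisp arcs and a staircase system with at most $k$ variables. The domains are disjoint lists of bundles. Each solution $y$ specifies an $s$-$t$ cut $Z(y)$ of $G+A$, and the bundles meeting $Z(y)$ are exactly those chosen by $y$. Moreover:*

1. *Let $Z=\delta(S)$ be a linked star cut with at most $K$ arcs that meets at most $k$ bundles. With probability $(bK)^{-O(K)}$, no arc of $A$ leaves $S$ and some solution $y^*$ has $Z(y^*)=\mathrm{core}_{G+A}(Z)$.*
2. *If $G$ has no negation, the system is monotone. In this case, solutions $y\le y'$ satisfy $R(y)\subseteq R(y')$, where $R(y)$ is the set reachable from $s$ in $G+A-Z(y)$.*

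*Proof.* Apply Theorem 4.1 with parameter $K$, and assume that it succeeds. Let $P_1,\dots,P_\lambda$ be the paths, and let $Z^*=\mathrm{core}_{G+A}(Z)$. On each path, the arcs before the arc of $Z^*$ have both ends in $S$. The arcs after it have both ends outside $S$.

If $\lambda=0$, return the system with no variables when $t$ is unreachable from $s$, and an unsatisfiable system otherwise. Assume from now on that $\lambda\ge1$.

**Choosing Candidates.** Partition the paths into at most $k$ classes according to the bundle containing their arc of $Z^*$. Let $B_a^*$ be the bundle of class $a$. Guess this partition, and then make three further random choices.

- Color each bundle from $\{0,\dots,k\}$. We require that $B_a^*$ gets color $a$, and that all other bundles meeting $Z$ get color $0$. Bundles of color $a$ are the *candidates* of class $a$.
- For each candidate $B$ and each path $P_i$ of its class, choose an arc $e_i(B)$ of $B$ on $P_i$. Discard $B$ if there is none. We require $e_i(B_a^*)\in Z^*$.
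- For each class, guess how condition 2 of Definition 6.1 holds. Either guess a path whose chosen arc is its first or last arc, or guess a spanning tree of directed, signed links on the paths of the class. Discard the candidates whose chosen arcs do not fit this guess.

All choices are correct with probability $(bK)^{-O(K)}$. If we guessed a first or last arc, the class has at most one candidate.

**Ordering Candidates.** Write $B<_iB'$ if $e_i(B)$ precedes $e_i(B')$ on $P_i$. Consider a tree link from $P_i$ to $P_j$ in class $a$, and a candidate $B<_iB_a^*$. Both ends of $e_i(B)$ lie in $S$. By the coloring, no arc of $B$ leaves $S$.

If the link is positive, an endpoint of $e_j(B)$ lies in $S$, so $B<_jB_a^*$. If it is negative, the negation of an endpoint lies in $S$. That endpoint is then outside $S$, so $B_a^*<_jB$.

We may therefore discard every candidate $B'$ for which some $B<_iB'$ has the wrong order on $P_j$. This takes one scan per link and retains $B_a^*$. On the survivors, the orders $<_i$ and $<_j$ agree for a positive link and are opposite for a negative link.

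List the survivors of class $a$ in their order on one of its paths. This list is the domain of $y_a$. Since the links form a spanning tree, the position of $e_i(y_a)$ is monotone in $y_a$ for every path $P_i$ of the class.

**Constraints.** An assignment $y$ selects one arc $e_i$ on each $P_i$. Let $Z(y)$ be the set of these arcs. We claim that $Z(y)$ is an $s$-$t$ cut if and only if
$$\mathrm{tail}(e_i)\not\leadsto\mathrm{head}(e_j)\quad\text{for all }i,j. \tag{6.1}$$

Suppose $Z(y)$ is a cut. Then $R(y)$ meets each $P_i$ in exactly the prefix ending at $\mathrm{tail}(e_i)$. Hence no residual arc leaves $R(y)$, and (6.1) follows.

Conversely, assume (6.1), and let $C(y)$ be the set reachable in $D$ from the tails. It meets each $P_i$ in the same prefix. Every arc of $G+A$ leaving $C(y)$ lies on a flow path, so it belongs to $Z(y)$. Thus $Z(y)$ is a cut. The two arguments also show that $R(y)=C(y)$.

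For a position $p$ on $P_i$, let $\varphi_{ij}(p)$ be the last position on $P_j$ reachable from it in $D$. This function is non-decreasing. One incremental search along $P_i$ computes it for all $j$. If $p_i$ is the position of $\mathrm{tail}(e_i)$, then (6.1) says that
$$\varphi_{ij}(p_i)\le p_j\quad\text{for all }i,j.$$
For paths in different classes, this is a staircase constraint. For paths in the same class, it is a domain restriction. The assignment $y^*_a=B_a^*$ is a solution, because $Z^*$ is a cut. This proves (1).

Without a negation, all links are positive, so all positions increase along the lists. The system is then monotone, and $y\le y'$ gives $C(y)\subseteq C(y')$. This proves (2). ∎

## 7 Bundled 2-SAT.

An instance of *Bundled 2-SAT* consists of clauses with one or two literals. Some clauses are *hard*, and the others are partitioned into weighted *bundles*. A solution is an assignment that satisfies the hard clauses and falsifies clauses in at most $k$ bundles. Its weight is the total weight of those bundles. The *graph* of a bundle joins two distinct variables if they occur together in one of its clauses.

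**Theorem 7.1.** *Suppose each bundle has at most $b$ clauses and a $2K_2$-free graph. Suppose also that an assignment satisfying the hard clauses falsifies at most $c$ clauses of any bundle. Then a solution can be found in randomized time $(bk)^{O(ck)}N$. A minimum-weight solution can be found in randomized time $(bk)^{O(ck)}2^{O(k^2\log k)}N\log W$.*

We use the following known result.

**Theorem 7.2** ([IOY14, RS14])**.** *Given a 2-CNF formula of size $N$ and an integer $p$, one can find an assignment falsifying at most $p$ clauses, or report that none exists, in time $2^{O(p)}N$.*

*Proof of Theorem 7.1.* We may assume $1\le c\le b$.

**Normalization.** Apply Theorem 7.2 with $p=ck$, using $p+1$ copies of each hard clause. If it finds no assignment, there is no solution. Otherwise negate variables so that its assignment is all zero.

The clauses falsified by this assignment contain at most $2p$ variables. Guess their values in an optimal solution and substitute them. If a hard clause becomes false, reject the guess. If a clause of a bundle becomes false, delete the bundle, record its weight and decrease the budget.

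The graph of each remaining bundle is an induced subgraph of its old graph, so it is still $2K_2$-free. Every binary clause is now satisfied by the zero assignment. It therefore has the form $x\to y$ or $\neg x\vee\neg y$.

**The Network.** The vertices of $G$ are the literals, together with $s$ and $t=\neg s$. We regard $s$ as true.

- A clause $\ell\vee\ell'$ gives the arcs $\neg\ell\to\ell'$ and $\neg\ell'\to\ell$.
- A unit clause $\ell$ gives the arcs $s\to\ell$ and $\neg\ell\to t$.

The two arcs of a clause are *mirrors* of each other. Hard clauses give crisp arcs. The other arcs inherit their bundles.

For a set $X$ of bundles, the clauses outside $X$ are satisfiable if and only if $G-X$ has no $s$-$t$ path. In one direction, no arc of a satisfied clause leads from a true literal to a false one.

For the other direction, let $R$ be the set reachable from $s$ in $G-X$. It contains no pair $\ell,\neg\ell$, since the mirror of a path from $s$ to $\neg\ell$ leads from $\ell$ to $t$. Set a variable $x$ to true exactly when $x\in R$. All literals in $R$ are then true, so all unit clauses outside $X$ hold. A binary clause outside $X$ has an arc whose tail is a variable. If that variable is true, the head lies in $R$, so the clause holds.

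**The Optimal Cut Is Linked.** Let $X$ be the set of bundles violated by an optimal solution, and take the assignment just constructed. Let $S$ be the set reachable from $s$ in $G$ through true literals. It contains $R$, and hence every true variable. It contains no pair $\ell,\neg\ell$. Every arc of $Z=\delta(S)$ belongs to a falsified clause. Thus $Z$ is a star cut contained in the bundles of $X$, and $|Z|\le2ck$.

We claim that *if the mirror of an arc of $Z$ has a variable as its tail, then this mirror is in $\mathrm{core}_G(Z)$.* Let the arc be $\ell\to\neg x$, with mirror $x\to\neg\ell$. The variable $x$ is true, so $x\in S$ and the mirror is in $Z$. Take a path from $s$ to $\ell$ within $S$. Its mirror leads from $\neg\ell$ to $t$ through false literals, so it avoids $Z$. This proves the claim.

Now let $\mathrm{core}_G(Z)\subseteq Z^*\subseteq Z$. Let $B$ be a bundle such that $Z^*\cap B$ has no arc incident with $s$ or $t$. Call a clause of $B$ *represented* if one of its arcs is in $Z^*$. All represented clauses are binary.

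By the claim, both variables of a represented clause occur, unnegated, as endpoints of its arcs in $Z^*$. If both its arcs are in $Z^*$, they have a negative link. Two represented clauses either share a variable or are joined by a clause of $B$, because the graph of $B$ is $2K_2$-free. A shared variable or an implication gives a positive link. A clause $\neg x\vee\neg x'$ gives a negative link. Hence $Z^*\cap B$ is connected by links, and $Z$ is linked.

**Putting the Pieces Together.** Apply Lemma 6.2 with $K=2ck$, and give each value the weight of its bundle. Every solution of the staircase system gives a set of bundles, within the budget, whose deletion makes the formula satisfiable. With probability $(bk)^{-O(ck)}$, all guesses are correct and one such set is contained in $X$. Solve the system by Lemma 5.1, and keep the best result of $(bk)^{O(ck)}$ independent runs. ∎

## 8 Boolean MinCSP: Proof of Theorem 1.2.

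Constraints with an empty relation are removed and charged at the start. A constraint may repeat a variable, which identifies vertices of its graph. Such an identification preserves $2K_2$-freeness once loops are deleted.

### 8.1 Bijunctive Languages.

Describe each relation by the unit clauses it implies, together with the binary clauses it implies on pairs of non-constant coordinates. The graph of this description is the Gaifman graph restricted to the non-constant coordinates. It is therefore $2K_2$-free. Make each constraint a bundle, and apply Theorem 7.1 with constant $b$ and $c$. This proves part (1).

### 8.2 IHS-B Languages.

Describe each relation by positive unit clauses, negative clauses, and the implications that give the edges of its arrow graph. Every other implication that it satisfies follows from unit clauses.

Build a network on the variables and two terminals $s,t$. A positive unit clause $x$ gives an arc $s\to x$, and an implication gives the corresponding arc. The arcs of one constraint form a bundle. There is no negation. As in [KKPW-III], we deal with negative clauses by branching when a tentative solution violates them.

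Take a solution. Let $S$ be the set reachable from $s$ after the arcs of its violated constraints are deleted. All variables in $S$ are true in that solution. Hence setting exactly these variables to true violates no additional constraint. Let $X$ be the set of constraints violated by this new assignment, so $|X|\le k$.

The star cut $Z=\delta(S)$ is contained in the bundles of $X$, and has at most $K=O(k)$ arcs. It is linked, because $2K_2$-freeness gives a positive link between any two implications of a bundle.

**The Algorithm.** We maintain a set $X_0$ of constraints already paid for, initially empty. The invariant is that $X_0\subseteq X$ and that no added arc leaves $S$. Repeat the following at most $k+K+1$ times.

1. Apply Lemma 6.2, and add its arcs $A$ to the network permanently.
2. For each variable of the staircase system, guess whether its value in $y^*$ belongs to $X_0$. If so, guess that value and fix it.
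3. Compute the least solution $y$ by Lemma 5.1. Set exactly the variables in $R(y)$ to true.
4. If this assignment violates at most $k$ constraints, return it.
5. Choose a falsified negative clause of a constraint $B\notin X_0$. Guess whether $B\in X$. If so, add $B$ to $X_0$. Otherwise guess a variable $v\notin S$ of the clause, and add the crisp arc $v\to t$.

A run stops without an answer if a step cannot be performed.

**Correctness.** Assume that all random choices succeed. By Step 2, the union of $X_0$ with the bundles of $y$ is no larger than its union with the bundles of $y^*$. The latter union is contained in $X$. Every arc leaving $R(y)$ belongs to a bundle of $y$. So if Step 4 does not return, the clause needed in Step 5 exists.

If $B\notin X$, this clause has a variable $v\notin S$, and the arc $v\to t$ preserves the invariant. By Lemma 6.2, we have $v\in R(y)\subseteq R(y^*)$. Thus some path from $s$ to $v$ avoids the current core of $Z$. This path contains an arc of $Z$, since $v\notin S$. Its last such arc enters the core when $v\to t$ is added.

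Every round that does not return therefore enlarges $X_0$ or the core. This happens at most $k+K$ times.

**The Running Time.** Each round takes time $k^{O(1)}N$ and succeeds with probability $k^{-O(k)}$. Hence $2^{O(k^2\log k)}$ independent runs suffice.

**Languages Without Arrows.** Here ordinary branching handles weights. Set a variable to true exactly when some remaining constraint contains it as a positive unit clause. If no negative clause is falsified, all remaining constraints hold.

Otherwise take the constraint containing a falsified negative clause. Add, for each variable of that clause, one constraint that forces it to be true. These $O(1)$ constraints cannot all be satisfied, so we branch on which one to delete. The search tree has depth at most $k$, and its lightest feasible leaf is optimal. This takes time $2^{O(k)}N$ and completes the proof of Theorem 1.2. ∎

## 9 Weighted Cut Problems: Proof of Theorem 1.3.

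The encodings in this section follow [KKPW-I] and [KMPSW24]. For the last two problems, one unweighted solution replaces iterative compression.

### 9.1 Weighted $st$-Cut and Chain SAT.

Weighted $st$-Cut is the case $\ell=1$ of Weighted $\ell$-Chain SAT. Make each given path a bundle. Add to it an arc from each of its vertices to each later one. This does not change reachability after any set of bundles is deleted. Any two arcs of a bundle now have a positive link.

Let $S$ be the set reachable from $s$ after an optimal solution is deleted. Then $\delta(S)$ is a linked star cut with $O(k)$ arcs, contained in the bundles of that solution. Lemma 6.2 gives a monotone system, which we solve by Lemma 5.1(2). We repeat this $2^{O(k\log k)}$ times.

### 9.2 Weighted Directed Feedback Vertex Set.

The algorithm of [LRS18] finds a feedback vertex set $F$ of size at most $k$, or reports that none exists, in time $2^{O(k\log k)}N$. Let $X$ be an optimal weighted solution. Guess $X\cap F$, delete it and charge it to the budget. Guess the order $f_1,\dots,f_r$ of $F\setminus X$ in a topological order of $G-X$.

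For every remaining vertex $v$ and every $i\le r$, introduce variables $v_i^-$ and $v_i^+$. The hard clauses are:

- $u_i^+\to v_i^-$ for every arc $uv$ and every $i$;
- $v_j^-\to v_i^-$ and $v_j^+\to v_i^+$ for every $v$ and all $i<j$;
- the unit clauses $(f_i)_i^+$ and $\neg(f_i)_i^-$ for every $i$.

Each $v\notin F$ has a bundle with the weight of $v$. It contains $v_i^-\to v_i^+$ for all $i$, and a copy of $v_j^-\to v_i^-$ for all $i<j$. Its graph is a clique with pendant edges, which is $2K_2$-free.

Given $X$, make $v_i^-$ true when a walk with at least one arc leads to $v$ from some $f_j$ with $j\ge i$, with no internal vertex in $X\cup F$. For $v\notin X\cup F$, put $v_i^+=v_i^-$. For $v\in X\setminus F$, make $v_i^+$ false. Make $(f_j)_i^+$ true exactly when $i\le j$. The guessed order ensures that the hard clauses hold. Only bundles of vertices in $X$ are violated.

Conversely, take an assignment satisfying the hard clauses, and delete the vertices whose bundles it violates. Any remaining cycle meets $F$. It therefore has a segment from some $f_j$ to some $f_i$ with $i\le j$ and no internal vertex in $F$. Along this segment, $(f_j)_j^+$ forces $(f_i)_i^-$, a contradiction.

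The instance has size $O(k^2N)$, with $b\le k^2$ and $c\le k$. Theorem 7.1 gives the stated bound.

### 9.3 Weighted Edge Multicut.

The algorithm of [ALLS26] finds, with high probability, an edge multicut of size at most $k$ if one exists. It takes time $f(k)N^{1+o(1)}$, where $N$ also counts the terminal pairs. Let $F$ be the set of endpoints of this multicut. Then $|F|\le2k$, and every path joining a terminal pair meets $F$.

Let $X$ be an optimal weighted solution. Guess the partition $F_1,\dots,F_r$ of $F$ induced by the components of $G-X$. Introduce a variable $v_i$ for every vertex $v$ and every $i\le r$. The hard clauses are:

- $v_i$ for every $v\in F_i$;
- $\neg v_i\vee\neg v_j$ for every $v$ and all $i<j$;
- $\neg p_i\vee\neg q_i$ for every terminal pair $(p,q)$ and every $i$.

Each edge $uv$ has a bundle with the weight of that edge. It contains $u_i\to v_i$ and $v_i\to u_i$ for all $i$, and a copy of $\neg u_i\vee\neg u_j$ for all $i<j$. Its graph is again a clique with pendant edges. Under the hard clauses, at most two of its clauses are false.

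Given $X$, make $v_i$ true when $v$ lies in the component of $G-X$ containing $F_i$. This satisfies the hard clauses and violates only bundles of edges in $X$.

Conversely, take an assignment satisfying the hard clauses, and delete the edges whose bundles it violates. A remaining path between a terminal pair $(p,q)$ would meet some $F_i$. It would force both $p_i$ and $q_i$ to be true, which is impossible.

Theorem 7.1 applies with $b=O(k^2)$ and $c=2$. Including all guesses, the time after finding $F$ is $2^{O(k^2\log k)}N\log W$. This completes the proof of Theorem 1.3. ∎
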